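\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\begin{document}

\title[Confidence intervals for CART]{Limit distribution and confidence intervals for CART in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a single CART tree with minimum leaf size $k$, grown greedily on $n$ observations in dimension $p$, without sample splitting and without any constraint on the balance of its splits. Risk bounds are known for greedy trees, but finding their limit distribution has been an open problem.

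We solve it for sparse models with many independent irrelevant covariates. Let $N_n(x)$ be the number of observations in the leaf containing $x$, and let $G_n(x)$ be the impurity decrease of the split that created this leaf. Under a sufficient impurity decrease condition, at a new design point $X_0$,
\[
\sqrt{N_n(X_0)/G_n(X_0)}\,\big(\hat f_n(X_0)-f_0(X_0)\big)\rightsquigarrow \LL .
\]
The limit $\LL$ is an explicit non-Gaussian Rademacher series that involves no parameter of the model. This gives asymptotically exact confidence intervals, for regression and for binary classification, which can be read off the fitted tree. We also show that the tree has $(3/4+o_P(1))n/k$ leaves and that its error has asymptotic variance $(3/2)\sigma^2\log p/k$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

The CART algorithm \cite{BFOS84} has been in routine use for four decades. Its theory has been slow to follow, because the responses that choose the partition are also the ones averaged over it. Earlier work falls into three groups.
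\begin{itemize}
\item (\emph{Consistency and risk bounds}) Additive models are treated in \cite{SBV15,KT24}. Polynomial rates under a sufficient impurity decrease condition are proved in \cite{CVFL22,MW23}, and stopping rules are compared in \cite{XCT26}. A concentration bound that is uniform over trees with balanced splits is given in \cite{WW15}.
\item (\emph{Modified trees}) Honest trees \cite{AI16} choose the partition and compute the averages on separate samples. Asymptotic normality of forests of honest, balanced trees is proved in \cite{WA18}. Inference for trees with randomized splits is developed in \cite{BHPD24}.
\item (\emph{Single splits and conditional inference}) Limit laws for a single split are found in \cite{BY02,BM07}. Inference conditional on selected parts of a tree is studied in \cite{NGW22} for Gaussian responses and in \cite{Nak26} for binary responses.
\end{itemize}

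These results do not give the distribution of the prediction error of an ordinary deep tree. Cattaneo, Klusowski and Yu \cite[Section 1]{CKY25}, writing about causal trees, single out as an open problem the distributional approximation of CART-based estimators without balance conditions. They also point out that a growing minimum node size does not settle matters until one can describe the resulting error and carry out valid inference. This paper provides such a theory for regression and classification trees in sparse high-dimensional models.

Let $\mathcal D_n=\{(X_i,Y_i)\}_{i=1}^n$ be independent copies of $(X,Y)\in[0,1]^p\times\R$, and write
\[
Y_i=f_0(X_i)+\xi_i,\qquad \E[\xi_i|X_i]=0,\qquad \E[\xi_i^2|X_i]=\sigma^2(X_i).
\]
For a box $A$, let $N_A$ be the number of design points in $A$ and $\bar Y_A$ the average of their responses. The tree $\cT$ starts from $[0,1]^p$. Every node $A$ with $N_A\ge 2k$ is split along one coordinate into the boxes $A',A''$ that maximize the \emph{gain}, or impurity decrease,
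\begin{equation}\label{eq:gain}
\frac{N_{A'}N_{A''}}{N_A}\big(\bar Y_{A'}-\bar Y_{A''}\big)^2\qquad\text{subject to } N_{A'}\wedge N_{A''}\ge k .
\end{equation}
The maximum is denoted by $G(A)$. Thresholds are placed midway between neighbouring observations in the node. Ties go to the smallest coordinate and then to the smallest threshold. For binary responses, \eqref{eq:gain} is proportional to the Gini criterion. If $A$ is the leaf containing $x$, we put
\[
\hat f_n(x)=\bar Y_A,\qquad N_n(x)=N_A,\qquad G_n(x)=G(\text{parent of }A).
\]

Two things stand in the way of a limit theory for $\hat f_n$.
\begin{enumerate}
\item The search over splits affects the leaf mean at leading order, so a central limit theorem within the leaf is of no use.
\item Greedy splits tend to fall near the ends of a node. Nothing in the algorithm prevents it from peeling off one small leaf at a time, so the depth and the shape of the tree have to be controlled probabilistically.
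\end{enumerate}
Our main result is that, for an independent copy $X_0$ of $X$,
\begin{equation}\label{eq:intro}
\sqrt{N_n(X_0)/G_n(X_0)}\,\big(\hat f_n(X_0)-f_0(X_0)\big)\rightsquigarrow\LL,
\end{equation}
where $\LL$ is the explicit series \eqref{eq:L} below. Its law does not depend on $f_0$, on the error distribution, or on the growth rates of $p$ and $k$. Consequently
\begin{equation}\label{eq:CI}
\mathcal I_n(x)=\Big[\hat f_n(x)\pm c_\delta\sqrt{G_n(x)/N_n(x)}\Big]
\end{equation}
has asymptotically exact coverage for a universal critical value $c_\delta$. The ratio $N_n(X_0)/k$ remains random in the limit, and \eqref{eq:intro} comes from its joint convergence with the error. Normalization by the size of a data-selected block was used in this way by Deng, Han and Zhang \cite{DHZ21} for isotonic regression.

The proof shows that, near the leaves, node sizes follow a continuous version of the critical beta-splitting model of Aldous \cite{Ald96}. It has two main ingredients. The first compares $\cT$ with the tree grown without one coordinate, which controls both end cuts and the law of the split positions. The second is a counting bound with a sharp constant, which shows that almost every split uses a new irrelevant coordinate and has gain close to $2\sigma^2\log p$.

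Section \ref{sec:main} states the assumptions and results and compares them with earlier approaches. All proofs are in the Appendix.

\subsection{Notation}

Throughout, $\ell=\log(np)$ and $P$ is the law of $X$. For a box $A$ we write
\begin{gather*}
\mu_A=\E[f_0(X)|X\in A],\qquad V(A)=\int_A(f_0-\mu_A)^2\,dP,\\
Q_A=\sum_{X_i\in A}(Y_i-\bar Y_A)^2 ,
\end{gather*}
and $\bar\xi_A$ for the average error in $A$. The population gain of a split is
\[
\Delta=V(A)-V(A')-V(A'')=\frac{P(A')P(A'')}{P(A)}(\mu_{A'}-\mu_{A''})^2 .
\]
The \emph{path} of a point is the sequence of nodes containing it. When convenient, a node is identified with its set of sample indices. Constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, do not depend on $n$. Limits are taken as $n\to\infty$ unless stated otherwise, and $\rightsquigarrow$ denotes weak convergence.

\section{Confidence interval: Greedy trees}\label{sec:main}

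\subsection{Assumptions}

\begin{assumption}\label{as:model}
Each coordinate of $X$ is uniform on $[0,1]$. For a fixed $s\ge0$, let $X_S$ consist of the first $s$ coordinates. The law of $(X_S,Y)$ does not depend on $n$, and the other coordinates are independent of each other and of $(X_S,Y)$. The function $f_0$ is bounded, and $\E[e^{|\xi|/C}|X]\le C$. Finally, $\sigma^2=\nu\circ f_0$, where $\nu$ is positive and Lipschitz on a compact interval containing the range of $f_0$.
\end{assumption}

We call the first $s$ coordinates \emph{signal} coordinates and the others \emph{noise} coordinates. The algorithm does not know which are which. The signal coordinates may be dependent. The variance condition covers homoscedastic regression, and also binary responses with success probabilities bounded away from $0$ and $1$.

\begin{assumption}\label{as:SID}
There are $\lambda\in(0,1)$ and $\omega\in[0,1/2]$ with the following property. If a box $A$ constrains only signal coordinates and $V(A)>0$, then $\sup\Delta\ge\lambda V(A)$, where the supremum is over splits with $P(A')\wedge P(A'')\ge\omega P(A)$.
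\end{assumption}

For $\omega=0$ this is the sufficient impurity decrease condition of \cite{CVFL22}, which is verified for many additive models in \cite{MW23}. For a non-additive example, let $X_S$ be uniform and let $f_0$ be $C^1$ with $c\le|\partial_jf_0|\le C$ for $j\le s$. Halving the longest signal side of $A$, of length $h$, gives $\Delta\ge P(A)c^2h^2/16$. The Efron--Stein inequality gives $V(A)\le P(A)sC^2h^2/12$. So the assumption holds with $\omega=1/2$ and $\lambda=3c^2/(4sC^2)$.

Let
\[
\phi(\lambda)=\frac{-\log_2(1-\lambda)}{1-\log_2(1-\lambda)}.
\]
This is the exponent in the risk bound of \cite{MW23}, which is $n^{-\phi(\lambda)}$ up to logarithmic factors.

\begin{assumption}\label{as:growth}
We have $\log\ell=o(\log p\wedge\log k)$ and $k\le n^\gamma$. Here $\gamma<\phi(\lambda)$ if $\omega>0$, and $\gamma<\phi(\lambda)/(1+\phi(\lambda))$ if $\omega=0$.
\end{assumption}

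The first condition says that $p$ and $k$ grow faster than every power of $\ell$. It holds when both are positive powers of $n$, so $p$ may be smaller or larger than $n$. For constant $f_0$ every $\gamma<1$ is allowed. For a linear function of one coordinate every $\gamma<2/3$ is allowed.

\subsection{Pivotal limit distribution theory}

Let
\[
g(m)=\frac{6}{\pi^2}\,\frac{\log(m-1)}{m-2},\qquad m>1 .
\]
Since $\int_0^1(-\log x)/(1-x)\,dx=\pi^2/6$, the restriction of $g$ to $(1,2)$ is a probability density. Let $M_0$ have this density. Let $U_j$ be uniform on $(0,1)$ and $\eps_j$ be fair signs, with all these variables independent. Define
\begin{equation}\label{eq:L}
M_{j+1}=M_j+\frac{M_j-2}{(M_j-1)^{U_j}-1},\qquad
\LL=\sum_{j=0}^\infty\eps_j\sqrt{\frac{M_0}{M_j}-\frac{M_0}{M_{j+1}}}\,.
\end{equation}
We have $M_{j+1}\ge M_j+1$, so the squared coefficients of the series sum to one. Conditioning on $(M_j)$ shows that $\LL$ is symmetric and
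\begin{equation}\label{eq:moments}
\E[\LL^2|M_0]=1,\qquad \E\LL^4<3,\qquad \Prob(|\LL|>t)\le2e^{-t^2/2}.
\end{equation}
In particular $\LL$ is not Gaussian. Its law is continuous, because a Rademacher series with infinitely many nonzero coefficients has no atoms.

\begin{theorem}\label{thm:main}
Under Assumptions \ref{as:model}--\ref{as:growth}, $G_n(X_0)/(2\sigma^2(X_0)\log p)\to1$ in probability, and
\[
W_n\equiv\bigg(\frac{N_n(X_0)}{k},\ \sqrt{\frac{N_n(X_0)}{G_n(X_0)}}\,\big(\hat f_n(X_0)-f_0(X_0)\big)\bigg)\rightsquigarrow(M_0,\LL).
\]
Moreover, for every bounded Lipschitz $\chi$, both $\E[\chi(W_n)|\mathcal D_n]$ and $\E[\chi(W_n)|X_{0,S}]$ converge in probability to $\E\chi(M_0,\LL)$.
\end{theorem}

The form of the limit has a short informal explanation. If $A'$ is a child of $A$, then \eqref{eq:gain} gives the identity
\begin{equation}\label{eq:increment}
(\bar Y_{A'}-\bar Y_A)^2=G(A)\big(N_{A'}^{-1}-N_A^{-1}\big).
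\end{equation}
Once the signal is exhausted, every split is the best of about $p$ noise coordinates, and $G(A)\approx2\sigma^2\log p$. Summing the increments along the path produces the series in \eqref{eq:L}. The standardized split statistic is approximately stationary in the logit of the split fraction, as in \cite{MS82}. The winning logit should therefore be uniform over its admissible range. The sequence $(M_j)$ lists the resulting node sizes, in units of $k$, from the leaf upwards.

\begin{corollary}\label{cor:constants}
Under Assumptions \ref{as:model}--\ref{as:growth}, the tree has $(3/4+o_P(1))n/k$ leaves, and
\[
\sqrt{\frac{k}{\sigma^2(X_0)\log p}}\,\big(\hat f_n(X_0)-f_0(X_0)\big)\rightsquigarrow\sqrt{2/M_0}\;\LL .
\]
The limit has mean zero and variance $3/2$.
\end{corollary}

\subsection{Confidence interval}

For $\delta\in(0,1)$, choose $c_\delta$ with $\Prob(|\LL|>c_\delta)=\delta$. It can be simulated directly from \eqref{eq:L}, and \eqref{eq:moments} gives $c_\delta\le\sqrt{2\log(2/\delta)}$.

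\begin{theorem}\label{thm:CI}
Under Assumptions \ref{as:model}--\ref{as:growth}, the interval \eqref{eq:CI} satisfies
\[
\Prob\big(f_0(X_0)\in\mathcal I_n(X_0)\big)\to1-\delta .
\]
The conditional coverage probabilities given $\mathcal D_n$, and given $X_{0,S}$, converge to $1-\delta$ in probability. The length satisfies
\[
\sqrt{k/(\sigma^2(X_0)\log p)}\;|\mathcal I_n(X_0)|\rightsquigarrow2c_\delta\sqrt{2/M_0}.
\]
In contrast, for any fixed $z$ and any $\hat\sigma=O_P(1)$, the coverage of the Wald interval $[\hat f_n(X_0)\pm z\hat\sigma/\sqrt{N_n(X_0)}]$ tends to zero.
\end{theorem}

Thus the intervals attached to one fitted tree cover $f_0$ on a fraction $1-\delta+o_P(1)$ of the population. They require no variance estimate, even for binary responses.

\subsection{Comparison with the approaches of \cite{WW15}, \cite{AI16} and \cite{NGW22}}

For $p$ of at least the order of $n$, Wager and Walther \cite{WW15} bound the deviation of all leaf means by a multiple of $\sqrt{\log n\log p/k}$. They require every child to keep a fixed fraction of its parent's observations. Their bound is simultaneous and needs no sparsity. Corollary \ref{cor:constants} concerns a typical point, and there it removes the factor $\sqrt{\log n}$, drops the balance condition, and identifies the constant and the law.

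An average of $N_n(X_0)$ fresh responses, as in an honest tree \cite{AI16}, has variance about $\sigma^2/N_n(X_0)$. By Theorem \ref{thm:main} and \eqref{eq:moments}, reusing the responses multiplies the asymptotic variance by exactly $2\log p$.

The intervals of \cite{NGW22} have exact conditional coverage for the mean of a selected region under Gaussian errors with known variance. Ours are asymptotic. They target $f_0(X_0)$, allow an unknown error law, and have an explicit length.

\begin{remark}
The inverse probability weighted causal tree is CART applied to a transformed outcome. In the constant-effect randomized experiment of \cite{CKY25}, that outcome satisfies Assumption \ref{as:model} with $s=0$. Our results therefore cover this tree when $p$ and the minimum leaf size satisfy Assumption \ref{as:growth}.
\end{remark}

\begin{remark}
We do not treat fixed $p$, dependent noise coordinates or forests, and we give no rate of convergence to the limit. The statements average over the noise coordinates of $X_0$, which decide the side that $X_0$ takes at each of the last splits.
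\end{remark}

\appendix

\section{Proofs in Section \ref{sec:main}}

Let $d(A)$ be the number of noise coordinates that the box $A$ constrains. Set
\[
D=\lceil\ell^3\rceil,\qquad \alpha_n=\sqrt{\log\ell/\log p},\qquad u_*=\sqrt{2(1-\alpha_n)\log p}.
\]
By Assumption \ref{as:growth}, $\alpha_n\to0$. Every fixed power of $\ell$ is $o(p^{\alpha_n})$, and is $o(k^c)$ for each $c>0$. We often use that a node with $N$ observations contains fewer than $N/k$ split nodes.

\subsection{Uniform bounds for boxes}

\begin{lemma}\label{lem:boxes}
With probability tending to one, $\max_i|Y_i|\le\ell^2$ and the following hold uniformly over boxes with $P(A)>0$. If $d(A)\le D+1$ and $N_A\vee nP(A)\ge k$, then
\begin{gather*}
\Big|\frac{N_A}{nP(A)}-1\Big|+|\bar Y_A-\mu_A|+|\bar\xi_A|\lesssim\sqrt{\frac{(d(A)+1)\ell}{N_A\vee nP(A)}}=o(1),\\
Q_A/N_A=\Var(Y|X\in A)+o(1)\asymp1 .
\end{gather*}
If $d(A)=0$, then $\sum_{X_i\in A}(f_0(X_i)-\mu_A)^2\lesssim nV(A)+\ell$.
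\end{lemma}

\begin{proof}
Call $A$ a grid box if its endpoints are multiples of $n^{-2}$. There are at most $e^{C(d+1)\ell}$ grid boxes with $d(A)=d$. Apply Bernstein's inequality and a union bound to the sums of $1$, $Y_i$, $\xi_i$ and $Y_i^2\wedge\ell^4$ over these boxes. For $d\le D+1$, each sum deviates from its mean by at most $C\sqrt{nP(A)(d+1)\ell}+\ell^{O(1)}$. Similarly, for $d=0$ and $\mu$ in a bounded grid of mesh $1/n$, the sum of $(f_0(X_i)-\mu)^2$ is at most twice its mean plus $C\ell$.

With probability tending to one, $\max_i|Y_i|\le\ell^2$ and each grid slab of width $n^{-2}$ contains $O(\ell)$ design points. Enlarging a box to a grid box then adds $O((d+1)\ell)$ points and probability $O((d+1)n^{-2})$. The claims follow because $\ell^{O(1)}=o(\sqrt k)$.
\end{proof}

Let $\Omega$ be the event that these inequalities hold. Let $\Omega_j\supset\Omega$ be the corresponding event for the boxes that leave coordinate $j$ unconstrained.

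\subsection{The splits offered by one noise coordinate}

In this subsection the responses are fixed numbers with $|Y_i|\le\ell^2$. Let $\cA$ be the union of two chains of index sets. Assume that any two members are nested or disjoint, and that $N_A\ge2k$ and $Q_A\asymp N_A$ for $A\in\cA$. Put $\rho(A,A')=\rho(A',A)=\sqrt{Q_{A'}/Q_A}$ if $A'\subset A$, and $\rho=0$ for disjoint sets.

Let $U_1,\dots,U_n$ be independent uniform variables. Let $A[m]$ consist of the $m$ indices in $A$ with the smallest $U_i$, and define
\[
Z_A(m)=\frac{\sum_{i\in A[m]}(Y_i-\bar Y_A)}{\sqrt{Q_A\,(m/N_A)(1-m/N_A)}} .
\]
The corresponding split has gain $Z_A(m)^2Q_A/N_A$. A \emph{cut} is a triple $(A,m,\varsigma)$ with $k\le m\le N_A-k$ and $\varsigma=\pm1$. Its \emph{score} is $\varsigma Z_A(m)$, and its \emph{position} is
\[
r=\log\frac{m}{N_A-m}\in[-R_A,R_A],\qquad R_A=\log(N_A/k-1).
\]
By the \emph{correlation} of two cuts we mean the number $\varsigma\varsigma'\rho(A,A')e^{-|r-r'|/2}$.

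\begin{lemma}\label{lem:column}
Fix thresholds $u_A\ge u_*$. The following hold uniformly over all the objects above.
\begin{enumerate}
\item For each $\cA_0\subset\cA$ there is a nondecreasing subadditive function $\varpi$ with the following property. Take a closed interval $I\subset[-\ell,\ell]$ and a sign, and consider the cuts with this sign, $A\in\cA_0$ and position in $I$. The probability that one of them has score $\ge u_A$ is at most $(1+o(1))\varpi(|I|)+O(p^{-5})$. If $|I|\ge2/k$ and $I\subset[-R_A,R_A]$ for all $A\in\cA_0$, the probability that one of them has score $>u_A$ is at least $(1-o(1))\varpi(|I|)-O(p^{-5})$.
\item For fixed $c\in(0,1]$, the probability that some two cuts with correlation at most $1-c$ both have score $\ge u_*$ is $O(p^{-1-c/4})$.
\item For large $n$, each cut has score $>u_*$ with probability at least $p^{-1+\alpha_n}/\ell$.
\end{enumerate}
\end{lemma}

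We use Zaitsev's inequality \cite[Theorem 1.1]{Zai87}, in the form given by Strassen's coupling theorem. Let $\Sigma$ be a sum of independent centred vectors in $\R^d$, each of norm at most $b$, and let $x>0$. Then $\Sigma$ can be coupled with a centred Gaussian vector $\Sigma'$ of the same covariance so that, for an absolute constant $C$,
\begin{equation}\label{eq:zaitsev}
\Prob(\|\Sigma-\Sigma'\|>x)\le Cd^{5/2}\exp\big(-x/(Cd^{5/2}b)\big).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:column}]
\emph{Step 1: a coupling.} Let $a_{A,i}=\one_{i\in A}(Y_i-\bar Y_A)/\sqrt{Q_A}$, so that $\langle a_A,a_{A'}\rangle=\rho(A,A')$. With $t=e^r/(1+e^r)$, put
\[
\W_A(r)=\sum_ia_{A,i}\frac{\one_{U_i\le t}-t}{\sqrt{t(1-t)}},\qquad \G_A(r)=\sum_ia_{A,i}O_i(r),
\]
where the $O_i$ are independent stationary Ornstein--Uhlenbeck processes with covariance $e^{-|r-r'|/2}$. Both fields have covariance $\rho(A,A')e^{-|r-r'|/2}$.

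Along each chain, $\log Q_A$ is monotone and ranges over an interval of length $O(\ell)$. Hence $\cA\times[-\ell,\ell]$ can be covered by $O(\ell^2x^{-4})$ balls of radius $x\le1$ in the $L_2$ distance of these fields. Choose an $\ell^{-5}$-net, of size $\ell^{O(1)}$, in the subset $\{|r|\le R_A+1\}$. On this subset the summands of $\W$ are $O(\ell^2/\sqrt k)$. Call $t$ a grid value if it is a multiple of $(np)^{-5}$. There is a coupling under which the following hold with probability $1-O(p^{-5})$.
\begin{itemize}
\item[(a)] $|\W-\G|\le\ell^{-3}$ on the net. This follows from \eqref{eq:zaitsev}.
\item[(b)] On $\cA\times[-\ell,\ell]$ we have $|\G|\le\ell-1$, and $\G$ varies by at most $\ell^{-3}$ between points at distance at most $\ell^{-5}$. This follows from Dudley's entropy bound and Gaussian concentration.
\item[(c)] For grid values with $|r|\le R_A+1$, $\W_A(r)$ is within $\ell^{-3}$ of its value at the nearest net point. For all grid values, $\#\{i\in A:U_i\le t\}$ is within $\ell\sqrt{N_At(1-t)}+\ell^2$ of $N_At$. Both follow from Bernstein's inequality and a union bound over $e^{O(\ell)}$ pairs $(A,t)$.
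\item[(d)] Any two of the $U_i$ are separated by a grid value.
\end{itemize}
Given a cut with position $r$, use (d) to choose a grid value $t$ with $A[m]=\{i\in A:U_i\le t\}$. By (c), its logit $r'$ satisfies $|r'-r|\lesssim\ell/\sqrt k$. As $\sum_ia_{A,i}=0$, we get $Z_A(m)=(1+O(\ell/\sqrt k))\W_A(r')$. Therefore
\begin{equation}\label{eq:couple}
|Z_A(m)-\G_A(r)|\le5\ell^{-3}\qquad\text{for all cuts.}
\end{equation}

\emph{Step 2: proof of (1).} Let $\Xi=\sup_{A\in\cA_0,\,r\in I}(\varsigma\G_A(r)-u_A)$. By stationarity and symmetry, $\Prob(\Xi>0)$ depends on $(I,\varsigma)$ only through $|I|$. Call it $\varpi(|I|)$. This function is nondecreasing and subadditive. Put $\eta=\ell^{-2}$. Consecutive positions are at most $2/k$ apart. By \eqref{eq:couple} and (b), it is thus enough to prove
\[
\Prob(\Xi>-\eta)\le(1+o(1))\Prob(\Xi>\eta)+O(p^{-5}).
\]
By (b) we may discard the sets with $u_A>\ell$.

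We condition on the maximizing index, as in \cite{CCK15}. By monotone approximation, assume $\Xi=\max_v(\zeta_v-u_v)$ for finitely many jointly Gaussian standard normal variables $\zeta_v$. After removing duplicates, their pairwise correlations are below one. Regress the other variables on $\zeta_v$. The event that $v$ is the maximizer then takes the form $\{\zeta_v\ge B_v\}$, with $B_v$ independent of $\zeta_v$. Writing $\bar\Phi$ for the normal tail function,
\[
\Prob(\Xi>x)=\sum_v\E\,\bar\Phi\big((u_v+x)\vee B_v\big).
\]
Passing from $x=\eta$ to $x=-\eta$ multiplies each term by at most
\[
\bar\Phi(u_v-\eta)/\bar\Phi(u_v+\eta)\le e^{2\eta(\ell+2)}=1+o(1).
\]

\emph{Step 3: proof of (2) and (3).} By \eqref{eq:couple} and (b), the event in (2) yields two signed values of $\G$ on the net that are at least $u_*-\eta$ and have correlation at most $1-c+o(1)$. Considering their sum, this has probability at most
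\[
\ell^{O(1)}\exp\Big(-\frac{(u_*-\eta)^2}{2-c+o(1)}\Big)=O(p^{-1-c/4}).
\]
The probability in (3) is at least $\bar\Phi(u_*+\eta)-O(p^{-5})\gtrsim p^{-1+\alpha_n}/\sqrt\ell$.
\end{proof}

\subsection{Removing one coordinate}

For a split node put $u(A)=\sqrt{G(A)N_A/Q_A}$, with $0/0=0$. We call a split node $A$
\begin{itemize}
\item \emph{regular} if $d(A)\le D$ and $u\ge u_*$ at $A$ and at all its ancestors;
\item \emph{eligible} if $d(A)\le D$ and all its strict ancestors are regular;
\item \emph{fresh} if it is split along a noise coordinate that it does not constrain.
\end{itemize}
A path is regular if all its split nodes are.

Let $X_0'$ be a second independent test point. For a noise coordinate $j$, let $\cT^{(j)}$ be the tree grown without that coordinate, and let $u^{(j)}$ be its standardized gains. Let $\Prob_j$ denote probability given everything except the $j$th coordinates of $X_1,\dots,X_n,X_0,X_0'$. The event $\Omega_j$ and the two paths in $\cT^{(j)}$ are fixed under $\Prob_j$. On $\Omega_j$ we apply Lemma \ref{lem:column} with
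\begin{equation}\label{eq:apply}
\begin{gathered}
\cA=\{\text{eligible nodes of $\cT^{(j)}$ on the paths of $X_0$ and $X_0'$}\},\\
U_i=X_{ij},\qquad u_A=u^{(j)}(A)\vee u_* .
\end{gathered}
\end{equation}

The algorithm has the following deterministic property. The paths of a point in $\cT$ and $\cT^{(j)}$ agree up to and including the first node $A$ that $\cT$ splits along $j$, and at that node $u(A)=\max_m|Z_A(m)|\ge u^{(j)}(A)$. Conversely, if $\max_m|Z_A(m)|>u^{(j)}(A)$ at a node of the path in $\cT^{(j)}$, then $\cT$ uses $j$ at $A$ or at one of its ancestors.

\begin{lemma}\label{lem:regular}
For an integer $b\ge1$, let $F_b$ be the number of regular fresh nodes on the path of $X_0$ with $2^bk\le N_A<2^{b+1}k$. Then $\E[F_b\one_\Omega]\le Cb$. Moreover, the path of $X_0$ is regular with probability tending to one.
\end{lemma}

\begin{proof}
Each split removes at least $k$ points, so $F_1\le2$. Let $b\ge2$. In \eqref{eq:apply}, let $\cA_0$ consist of the eligible nodes on the path of $X_0$ with size in $[2^bk,2^{b+1}k)$. Put $\varpi_j=\varpi(2)\one_{\Omega_j}$. A node counted by $F_b$ and split along $j$ belongs to $\cA_0$ and has a cut with score $\ge u_A$. The possible positions are covered by $O(b)$ intervals of length two. Lemma \ref{lem:column}(1) gives
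\begin{equation}\label{eq:Fb}
\E[F_b\one_\Omega]\lesssim b\sum_j(\E\varpi_j+p^{-5}).
\end{equation}

We bound the sum by counting balanced splits. Since $R_A\ge\log3>1$ on $\cA_0$, with $\Prob_j$-probability at least $\varpi_j/2-O(p^{-5})$ some $A\in\cA_0$ has a cut with position in $[-1,1]$ and score $>u_A$. In that case $\cT$ first uses $j$ at a node $A'\supset A$ of the path, with a cut of score $\ge u_*$. By Lemma \ref{lem:column}(2), outside an event of probability $O(p^{-1-c})$, this cut has position in $[-2,2]$ and $N_{A'}\le CN_A$. A split with position in $[-2,2]$ multiplies the node size by at most $1/(1+e^{-2})$. So the path contains only $O(1)$ such splits with sizes in $[2^bk,C2^{b+1}k]$. Different $j$ give different splits. Hence $\sum_j\E\varpi_j=O(1)$, and the first claim follows from \eqref{eq:Fb}.

Let $E$ be the event that the path of $X_0$ has an eligible node that is not regular. Let $E_j$ be the same event for $\cT^{(j)}$. On $E_j\cap\Omega_j$, this node has $u^{(j)}<u_*$. By Lemma \ref{lem:column}(3), with $\Prob_j$-probability at least $p^{-1+\alpha_n}/\ell$, the path in $\cT$ first uses $j$ at a node with $d\le D$. At most $D+1$ coordinates can have this property, so
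\[
\sum_j\Prob(E_j\cap\Omega_j)\le(D+1)\ell\,p^{1-\alpha_n}.
\]
On $E$, the event $E_j$ holds for all but at most $D+1$ noise coordinates. Thus $\Prob(E\cap\Omega)\lesssim\ell^4p^{-\alpha_n}\to0$.

Outside $E$, a path that is not regular contains $D+1$ regular fresh nodes. Since $\sum_b\E[F_b\one_\Omega]\lesssim\ell^2$, this has probability $O(\ell^2/D)+o(1)=o(1)$.
\end{proof}

\subsection{The gains of the splits}

We first separate the part of the tree that fits the signal. For a large constant $C_1$, put $v=C_1\ell$ if $\omega>0$ and $v=C_1k$ if $\omega=0$. Call a node \emph{active} if its strict ancestors are active, $nV(A)\ge v$, and, when $\omega>0$, also $nP(A)\ge2k/\omega$. The maximal inactive nodes partition $[0,1]^p$, and we call them \emph{cells}. A cell $B$ is \emph{resolved} if $nV(B)<v$. For $x$ in a cell $B$, set
\[
w(x)=\nu(\mu_B),\qquad \varrho(x)=(f_0(x)-\mu_B)\one\{B\text{ is resolved}\}.
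\]
We write $w_A$ for the value of $w$ on a node $A$ inside a cell. The next lemma uses the geometric decrease of impurity from \cite{CVFL22,MW23}.

\begin{lemma}\label{lem:signal}
On $\Omega$, for large $n$, every active node is regular and is split along a signal coordinate. The number $J_0$ of cells satisfies $J_0v=o(n/k)$. The unresolved cells have total probability $o(1)$, and
\begin{equation}\label{eq:residual}
n\int\varrho^2\,dP+\sum_i\varrho(X_i)^2=o(n/k).
\end{equation}
\end{lemma}

\begin{proof}
Choose $\lambda_1<\lambda_2<\lambda_3<\lambda$ so that the bound on $\gamma$ in Assumption \ref{as:growth} still holds with $\lambda_1$. Let $A$ be active, and assume by induction that $d(A)=0$. Assumption \ref{as:SID} provides a split with $\Delta\ge\lambda_3V(A)$ whose two parts have probability at least $2k/n$. For $\omega>0$ the last property follows from the definition of an active node. For $\omega=0$ it follows from $\Delta\le4\|f_0\|_\infty^2(P(A')\wedge P(A''))$ when $C_1$ is large. By Lemma \ref{lem:boxes}, this split satisfies the constraint in \eqref{eq:gain}.

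The same lemma shows that the square root of the gain of any admissible split of $A$ is $(1+o(1))\sqrt{n\Delta}+O(\sqrt\ell)$. For large $C_1$, the chosen split therefore has $\Delta\ge\lambda_2V(A)$ and $u(A)\ge u_*$. It is along a signal coordinate, since noise coordinates have $\Delta=0$.

Let $\beta=1-\phi(\lambda_1)$, so that $2^{1-\beta}(1-\lambda_1)^\beta=1$. By concavity,
\[
V(A')^\beta+V(A'')^\beta\le2^{1-\beta}(1-\lambda_2)^\beta V(A)^\beta,
\]
and the factor on the right is less than one. So the sum of $V(A)^\beta$ over all active nodes is bounded, and $J_0\lesssim(n/v)^\beta$. It follows that $J_0vk/n\lesssim k(v/n)^{\phi(\lambda_1)}\to0$. Each unresolved cell has probability $O(k/n)$. By Lemma \ref{lem:boxes}, each resolved cell contributes $O(v)$ to the left side of \eqref{eq:residual}.
\end{proof}

Next we bound how much noise any tree can fit. Write $\sigma_i=\sigma(X_i)$ and
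\[
\Lambda(h)=2\sum_i\xi_ih_i-\sum_i\sigma_i^2h_i^2,\qquad b_n=\ell^3/\sqrt k .
\]

\begin{lemma}\label{lem:budget}
With probability tending to one the following holds. Take any tree of axis-parallel splits whose nodes satisfy $N_A\ge k$ and $d(A)\le D+1$, and let $J'$ be its number of fresh nodes. If $h\in\R^n$ is constant on its leaves and $\|h\|_\infty\le b_n$, then
\[
\Lambda(h)\le2J'\log p+C(n/k)\log\ell .
\]
\end{lemma}

\begin{proof}
Condition on the design. For small $t$ we have $\log\E[e^{t\xi_i}|X_i]\le\sigma_i^2t^2/2+C|t|^3$. Let $\mathcal H$ be a finite family of vectors, depending only on the design, with sup-norms at most $\ell^{O(1)}/\sqrt k$. By Markov's inequality, with probability at least $1-e^{-n/(3k)}$,
\begin{equation}\label{eq:finite}
\max_{h\in\mathcal H}\Lambda(h)\le2\log|\mathcal H|+n/k .
\end{equation}

Put $\theta=\ell^{-20}$ and $\kappa=\lfloor\theta k\rfloor$. Round the values of $h$ towards zero to multiples of $\theta b_n$, and call the result $h'$. On $\Omega$ we have $|\bar\xi_A|\le b_n$ on each leaf, so $|\Lambda(h)-\Lambda(h')|\lesssim\theta nb_n^2=o(n/k)$.

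We now round the tree. Working down from the root, we attach to each node a set of indices and an integer interval of the same length. The root receives $\{1,\dots,n\}$ and $(0,n]$. Suppose a node has received the interval $(a,a']$, and that $m$ of its attached indices lie below its threshold. Round $a+m$ down to a multiple $a''$ of $\kappa$. By induction $a$ is a multiple of $\kappa$, so $a\le a''\le a'$. The left child receives $(a,a'']$ and the $a''-a$ attached indices that are smallest in the split coordinate. The right child receives the rest.

Each split misdirects fewer than $\kappa$ indices, so at most $\theta n$ indices end in a wrong leaf. Let $h''$ give each index the $h'$-value of the leaf where it ends.

Given the design, $h''$ is determined by the following information.
\begin{itemize}
\item The shape of the tree and the set of fresh nodes: $e^{O(n/k)}$ choices.
\item The numbers $a''$, which are nondecreasing from left to right, and the leaf values: $(C/\theta)^{2n/k}$ choices.
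\item The split coordinates: at most $p$ choices at a fresh node and $D+1+s$ at any other node.
\end{itemize}
Thus, for given $J'$, there are at most $\exp(J'\log p+C(n/k)\log\ell)$ vectors $h''$. Applying \eqref{eq:finite} for each $J'\le n/k$ proves the asserted bound for $\Lambda(h'')$.

It remains to compare $h'$ with $h''$. Specifying the exact rank of each split shows that $h'-h''$ lies in a family of size $e^{Cn\ell/k}$. Also $\|h'-h''\|^2\le4\theta nb_n^2$. Applying \eqref{eq:finite} to the vectors $\theta^{-1/2}(h'-h'')$ gives
\[
\langle\xi,h'-h''\rangle\le C\theta^{1/2}(nb_n^2+n\ell/k)=o(n/k).
\]
The quadratic terms of $\Lambda(h')$ and $\Lambda(h'')$ differ by $O(\theta nb_n^2)=o(n/k)$.
\end{proof}

Let $\cN$ be the set of regular nodes of $\cT$ that lie in resolved cells.

\begin{lemma}\label{lem:gains}
With probability tending to one, all but $o(n/k)$ nodes of $\cN$ are fresh, and
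\[
\sum_{A\in\cN}\Big|\frac{G(A)}{2w_A\log p}-1\Big|=o(n/k).
\]
\end{lemma}

\begin{proof}
Consider the tree whose split nodes are the active nodes and the members of $\cN$. It satisfies the conditions of Lemma \ref{lem:budget}, and all of its $J'$ fresh nodes lie in $\cN$. Let $\Pi$ be the orthogonal projection of $\R^n$ onto the vectors that are constant on its leaves and sum to zero on every cell. We identify $w$ and $\varrho$ with their vectors of values at the design points. Then $\Pi$ commutes with multiplication by $w$, its range vanishes on unresolved cells, and $\Pi Y=\Pi\xi+\Pi\varrho$. The contrasts of different splits are orthogonal, so
\[
\sum_{A\in\cN}G(A)/w_A=\|\Pi Y/\sqrt w\|^2 .
\]
Take $h=\Pi\xi/w$. Lemma \ref{lem:boxes} gives $\|h\|_\infty\le b_n$. Wherever $h_i\ne0$ we have $|\sigma_i^2-w_i|\lesssim|\varrho_i|$. By \eqref{eq:residual},
\[
\Lambda(h)=\|\Pi\xi/\sqrt w\|^2+O(b_n^2\sqrt n\,\|\varrho\|)=\|\Pi\xi/\sqrt w\|^2+o(n/k).
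\]
Lemma \ref{lem:budget} and \eqref{eq:residual} now yield
\begin{equation}\label{eq:upper}
\sum_{A\in\cN}\Big(\frac{G(A)}{2w_A\log p}-1\Big)\le J'-|\cN|+o(n/k).
\end{equation}

For $A\in\cN$ we have $G(A)\ge u_*^2Q_A/N_A$, and
\[
Q_A/N_A\ge w_A-C\,\E[\,|\varrho(X)|\mid X\in A]-o(1).
\]
So the summand in \eqref{eq:upper} is at least $-o(1)$ unless $\E[\varrho(X)^2|X\in A]>k^{-1/2}$. The maximal nodes of $\cN$ with the latter property are disjoint, and by \eqref{eq:residual} they have total probability $o(1)$. They contain $o(n)$ observations, and hence $o(n/k)$ split nodes. Every summand is at least $-1$, so the negative parts in \eqref{eq:upper} sum to $o(n/k)$. Since $J'\le|\cN|$, both claims follow.
\end{proof}

\subsection{The limiting chain of node sizes}

Let $(m_t)$ be the decreasing Markov chain with transition density
\begin{equation}\label{eq:kernel}
q(m,m')=\frac{\one\{1\le m'\le m-1\}}{(m-m')\log(m-1)},\qquad m>2,
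\end{equation}
stopped at the first time $\tau$ with $m_\tau\le2$. With independent fair signs $\eps_t$, put
\begin{equation}\label{eq:Gamma}
\Gamma=\bigg(m_\tau,\ \sum_{t<\tau}\eps_t\sqrt{\frac{m_\tau}{m_{t+1}}-\frac{m_\tau}{m_t}}\bigg).
\end{equation}
This is a continuous-state analogue of the harmonic descent chain of the critical beta-splitting tree. Aldous and Janson \cite{AJ24} describe the fringe of that tree by reversing the chain, and we use the same device in the second half of the next proof.

\begin{lemma}\label{lem:chain}
As $m_0\to\infty$, we have $\Gamma\rightsquigarrow(M_0,\LL)$.
\end{lemma}

\begin{proof}
Fix a bounded Lipschitz $\chi$ and let $F(m)=\E[\chi(\Gamma)|m_0=m]$. Let $z\ge4$ and $m_0\ge2z$, and let $e_z$ be the first state that is at most $z$. Given the preceding state, $e_z$ has an increasing density on an interval that starts at $1$ and contains $[1,z-1]$. Hence
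\begin{equation}\label{eq:entrance}
\Prob(e_z\le y)\le2y/z .
\end{equation}
The part of the sum in \eqref{eq:Gamma} accumulated before reaching $e_z$ has second moment at most $2\E e_z^{-1}$. It follows that
\begin{equation}\label{eq:harmonic}
F(m_0)=\E F(e_z)+o(1)\qquad\text{as }z\to\infty,\text{ uniformly in }m_0\ge2z .
\end{equation}

Let $\psi$ equal $1$ on $[1,z]$, equal $0$ on $[2z,\infty)$, and be linear in between. For $m>z$,
\[
\int(\psi(m')-\psi(m))\,q(m,m')\,dm'\le\frac{16z}{m\log(m-1)} .
\]
For $m\le4z$ this follows from $\psi(m')-\psi(m)\le(m-m')/z$. For $m>4z$ it follows because $m-m'\ge m/2$ on the support of $\psi$. Summing over the steps before $e_z$ shows that, for $y\in[1,z-1]$, the density of $e_z$ at $y$ is
\[
\E\sum_{t:\,m_t>z}q(m_t,y)\ \ge\ \E\sum_{t:\,m_t>z}\frac1{m_t\log(m_t-1)}\ \ge\ \frac1{16z}.
\]
So two copies of $e_z$ from different starting points can be coupled to agree with probability at least $1/32$. Let $\mathrm{osc}=\limsup_{m\to\infty}F(m)-\liminf_{m\to\infty}F(m)$. Then \eqref{eq:entrance} and \eqref{eq:harmonic} give $\mathrm{osc}\le(31/32)\,\mathrm{osc}$. Thus $F$ has a limit at infinity.

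To identify it, note from \eqref{eq:L} that for $m\ge m'+1$,
\[
\Prob(M_{j+1}>m\mid M_j=m')=\frac{\log\big((m-2)/(m-m')\big)}{\log(m'-1)} .
\]
Differentiating, the transition density of $(M_j)$ is $g(m)q(m,m')/g(m')$. So $(M_0,\dots,M_j)$ has density
\[
g(y_j)\,q(y_j,y_{j-1})\cdots q(y_1,y_0)\,\one\{y_0<2\}.
\]
Let $M^{(z)}$ be the largest $M_j$ not exceeding $z$. Imposing $M_j\le z<M_{j+1}$ multiplies this density by a function of $y_j$ that does not depend on $j$. Therefore, given $M^{(z)}$, the states below it form the chain \eqref{eq:kernel} started at $M^{(z)}$. The remaining terms of $\LL$ have second moment at most $2\E[1/M^{(z)}]$, and $M^{(z)}\to\infty$ almost surely. Hence $\E\chi(M_0,\LL)=\lim_{z\to\infty}\E F(M^{(z)})=\lim_{m\to\infty}F(m)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Fix an integer $K\ge4$. Let $A_0$ be the first node on the path of $X_0$ with at most $Kk$ observations. Let $A_1,\dots,A_\tau$ be the later nodes, so that $\tau<K$. We now use $m_t$ for $N_{A_t}/k$ and $\eps_t$ for the sign of $\bar Y_{A_{t+1}}-\bar Y_{A_t}$. For $t\ge\tau$ we set $m_{t+1}=m_t$ and $\eps_t=0$. Let $\Gamma_{n,K}$ be \eqref{eq:Gamma} evaluated at these quantities. We call a family of random variables $\zeta_{n,K}$ \emph{small} if $\lim_{K}\limsup_n\Prob(|\zeta_{n,K}|>x)=0$ for every $x>0$.

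\medskip\noindent
\emph{Step 1: reduction to the last splits.} On $\Omega$, a family of $o(n/k)$ nodes with $N_A\le Kk$ and $d(A)\le D+1$ has total probability $o(1)$. By Lemmas \ref{lem:regular}, \ref{lem:signal} and \ref{lem:gains}, with probability tending to one $X_0$ lies in a resolved cell $B$ with $N_B>Kk$, its path is regular, and
\begin{equation}\label{eq:last}
A_t\text{ is fresh and }G(A_t)=(2+o(1))\,w(X_0)\log p\qquad\text{for all }t<\tau .
\end{equation}
By \eqref{eq:residual}, $w(X_0)/\sigma^2(X_0)\to1$ in probability.

Let $\cN_K=\{A\in\cN:N_A>Kk\}$. On $\Omega$, a regular node contains $X_0$ with conditional probability $P(A)\ge N_A/(2n)$. By Lemma \ref{lem:regular}, the expected number of fresh nodes in $\cN_K$, on $\Omega$, is at most a constant times
\[
\sum_{b:\,2^{b+1}>K}\frac{bn}{2^bk}\lesssim\frac nk\cdot\frac{\log K}{K}.
\]
Together with Lemma \ref{lem:gains}, this shows that
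\begin{equation}\label{eq:top}
\frac kn|\cN_K|\qquad\text{and}\qquad\frac{k}{n\log p}\sum_{A\in\cN_K}G(A)\qquad\text{are small.}
\end{equation}

With probability tending to one, $A_0$ is a child of a node in $\cN_K$. The children with at most $yk$ observations have total probability at most $4yk|\cN_K|/n$. So $1/m_0$ is small. In view of \eqref{eq:last}, this proves the assertion about $G_n(X_0)$.

Next write
\[
\bar Y_{A_0}-f_0(X_0)=(\bar Y_{A_0}-\bar Y_B)+(\bar Y_B-\mu_B)-\varrho(X_0),
\]
and take mean squares over $X_0$, on the event described before \eqref{eq:last}. By orthogonality of the splits, the first term contributes at most $(2/n)\sum_{A\in\cN_K}G(A)$. The second contributes $O(J_0\ell/n)=o(1/k)$ by Lemmas \ref{lem:boxes} and \ref{lem:signal}. The third contributes $o(1/k)$ by \eqref{eq:residual}. Thus $\sqrt{k/\log p}\,(\bar Y_{A_0}-f_0(X_0))$ is small by \eqref{eq:top}. Adding the increments \eqref{eq:increment} from $A_0$ to $A_\tau$ and using \eqref{eq:last}, we conclude that
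\begin{equation}\label{eq:reduce}
W_n-\Gamma_{n,K}\quad\text{and}\quad 1/m_0\quad\text{are small.}
\end{equation}

\medskip\noindent
\emph{Step 2: the law of one split.} To obtain the conditional statements we carry along a uniformly bounded weight $\Theta_n$. It is either a function of $X_{0,S}$, or a function of $W_n'$ multiplied by the indicator that the path of $X_0'$ is regular. Here $W_n'$ is $W_n$ computed at $X_0'$.

Fix $t<K$, a number $R_0>0$ and a large integer $H$. Let $\Psi$ be a bounded function of $(\Theta_n,m_0,\dots,m_t,\eps_0,\dots,\eps_{t-1})$, multiplied by
\[
\one\{t<\tau,\ R_{A_t}\ge R_0,\ X_0'\notin A_t\}.
\]
The condition $X_0'\notin A_t$ fails with probability $o(1)$. Divide $[-R_{A_t},R_{A_t}]$ into $H$ intervals of equal length $a$, so that $2R_0/H\le a\le2(\log K)/H$. The \emph{type} of the split at $A_t$ is the pair formed by the interval containing its position and the sign of its statistic $Z$. There are $2H$ types. We claim that for each type $\iota$,
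\begin{equation}\label{eq:type}
\E\big[\Psi\,\one\{\text{the type is }\iota\}\big]=\frac{\E\Psi}{2H}+O\Big(\frac{\log K}{H^2}\Big)+o(1),
\end{equation}
where the constant in $O(\cdot)$ does not depend on $H$.

Let $C_j$ be the event that $A_t$ is regular, fresh and split along $j$. Let $A$ and $\Psi^{(j)}$ be the versions of $A_t$ and $\Psi$ computed from $\cT^{(j)}$. On $C_j$ we have $A_t=A$, and $A$ is eligible in $\cT^{(j)}$. We may therefore work under $\Prob_j$, on $\Omega_j$, and assume that $A$ is eligible, $R_A\ge R_0$ and $X_0'\notin A$. Use \eqref{eq:apply} with $\cA_0=\{A\}$. Below, \emph{negligible} means $O(p^{-1-c})$, with constants depending on $K$, $R_0$ and $H$.

Every node on the path of $X_0'$ is either disjoint from $A$ or a strict ancestor of $A$. If $A'$ is a strict ancestor and $\tilde A$ is the sibling of $A$, then
\[
\rho(A,A')^2\le\frac{Q_A}{Q_A+Q_{\tilde A}}\le1-\frac cK .
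\]
By Lemma \ref{lem:column}(2), outside an event of negligible probability, a cut of $A$ with score $\ge u_*$ has two consequences.
\begin{itemize}
\item[(i)] No strict ancestor of $A$, and no eligible node on the path of $X_0'$, has a cut with score $\ge u_*$.
\item[(ii)] Every other cut of $A$ with score $\ge u_*$ has the same sign, and its position differs by less than $a^2$.
\end{itemize}
Under (i), the ancestors of $A$ are split in the same way in both trees. The path of $X_0'$ is either regular and identical in both trees, or has the same first non-regular split node in both. Hence $\Psi=\Psi^{(j)}$ on $C_j$, outside an event of negligible probability.

On $C_j$ with type $\iota$, some cut of type $\iota$ has score $\ge u_A$. Conversely, suppose that a cut of type $\iota$ has score $>u_A$ and lies at distance at least $a^2$ from the ends of its interval. Then (i) and (ii) imply that $C_j$ occurs with type $\iota$. By Lemma \ref{lem:column}(1), up to negligible terms,
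\[
(1-o(1))\,\varpi(a-2a^2)\le\Prob_j(C_j,\text{ type }\iota)\le(1+o(1))\,\varpi(a).
\]
An interval of length $a$ contains $\lfloor1/(3a)\rfloor$ intervals of length $2a^2$ separated by gaps of length $a^2$. Bonferroni's inequality and Lemma \ref{lem:column}(1)--(2) give $\varpi(2a^2)\le Ca\,\varpi(a)$, up to a negligible term. By subadditivity, $\varpi(a-2a^2)\ge(1-Ca)\varpi(a)$ up to a negligible term. These bounds do not depend on $\iota$. Consequently, for large $n$,
\[
\Prob_j(C_j,\text{ type }\iota)=\frac{1+O(a)}{2H}\,\Prob_j(C_j)+O(p^{-1-c}).
\]
Multiply by $\Psi^{(j)}\one_{\Omega_j}$, take expectations and sum over $j$. The negligible terms add up to $o(1)$. The events $C_j$ are disjoint, and by Step 1 their union contains $\{t<\tau\}$ up to probability $o(1)$. Also $\Omega\subset\Omega_j$ for every $j$. This proves \eqref{eq:type}.

\medskip\noindent
\emph{Step 3: convergence to the chain.} For fixed $K$, pass to a subsequence along which $(\Theta_n,(m_t,\eps_t)_{t\le K})$ converges in law, jointly with the positions and signs of the splits. Let $H\to\infty$ in \eqref{eq:type}, and then $R_0\to0$. In the limit, given the weight and the past, and on $\{m_t>2\}$, the position $r$ is uniform on $[-R,R]$ with $R=\log(m_t-1)$. The sign is fair and independent of $r$.

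Condition on the sample, on $X_0'$, on $X_{0,S}$ and on $A_t$. At a fresh node, the split coordinate of $X_0$ is still uniform on $[0,1]$. By Lemma \ref{lem:boxes}, $X_0$ enters each child with probability $1+o(1)$ times that child's share of the observations. The left child has size $y=m_te^r/(1+e^r)$ in units of $k$, with limiting density $m_t/(2Ry(m_t-y))$. The right child has the same law. So $m_{t+1}$ has limiting conditional density
\[
2\cdot\frac y{m_t}\cdot\frac{m_t}{2Ry(m_t-y)}=q(m_t,y).
\]
The variable $\eps_t$ equals the sign of the split if $X_0$ goes left, and its negative otherwise. It is therefore fair and independent of $m_{t+1}$. On $\{m_0>2\}$, no later state equals $2$, almost surely, because $q$ is a density. By induction on $t$, conditionally on the weight and on $m_0>2$, the limit is the stopped chain \eqref{eq:kernel} with independent fair signs.

\medskip\noindent
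\emph{Step 4: conclusion.} Let $\bar\chi=\E\chi(M_0,\LL)$. Combine Step 3 with Lemma \ref{lem:chain} and \eqref{eq:reduce}, and let $K\to\infty$. This gives
\[
\E\big[\Theta_n(\chi(W_n)-\bar\chi)\big]\to0 .
\]
The choice $\Theta_n=1$ proves the weak convergence. Taking for $\Theta_n$ the sign of $\E[\chi(W_n)|X_{0,S}]-\bar\chi$ proves convergence of this conditional expectation in $L_1$. Finally, take
\[
\Theta_n=(\chi(W_n')-\bar\chi)\,\one\{\text{the path of $X_0'$ is regular}\}.
\]
The indicator tends to one in probability by Lemma \ref{lem:regular}. Given $\mathcal D_n$, the variables $W_n$ and $W_n'$ are independent and identically distributed. Hence $\E(\E[\chi(W_n)|\mathcal D_n]-\bar\chi)^2\to0$. \qed

\subsection{Proof of Corollary \ref{cor:constants} and Theorem \ref{thm:CI}}

Substituting $x=m-1$ gives
\[
\E\frac1{M_0}=\frac6{\pi^2}\int_0^1\frac{-\log x}{1-x^2}\,dx=\frac6{\pi^2}\sum_{j\ge0}\frac1{(2j+1)^2}=\frac34 .
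\]
The limit law in Corollary \ref{cor:constants} follows from Theorem \ref{thm:main} by continuous mapping. By \eqref{eq:moments}, its variance is $2\E M_0^{-1}=3/2$.

On $\Omega$, a leaf at the end of a regular path has $P(A)=(1+o(1))N_A/n$. By Lemma \ref{lem:regular}, these leaves have total probability $1-o_P(1)$. The other leaves therefore contain $o_P(n)$ observations, and there are $o_P(n/k)$ of them. Thus
\[
\frac kn\,\#\{\text{leaves}\}=\E\big[k/N_n(X_0)\,\big|\,\mathcal D_n\big]+o_P(1)=\frac34+o_P(1).
\]

The law of $\LL$ is continuous. The three coverage statements in Theorem \ref{thm:CI} follow from Theorem \ref{thm:main} by approximating the indicator of $[-c_\delta,c_\delta]$ from above and below by Lipschitz functions. The statement on the length follows from the limits of $N_n(X_0)/k$ and $G_n(X_0)$. Finally, $G_n(X_0)\to\infty$ in probability and $\Prob(\LL=0)=0$. So $\sqrt{N_n(X_0)}\,|\hat f_n(X_0)-f_0(X_0)|\to\infty$ in probability, which proves the claim about the Wald interval. \qed

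\end{document}
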